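# Explicit anytime codes up to capacity with the Blokh–Zyablov exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sukhavasi and Hassibi proved that random causal linear codes are anytime reliable at every rate below capacity, and decoded them efficiently on the erasure channel. For every binary-input symmetric channel with finite output alphabet and every rate below capacity, we construct a deterministic linear anytime code with worst-case polynomial-time encoding and decoding. It attains every exponent below the Blokh–Zyablov exponent. Near capacity this is within a factor $4+o(1)$ of the optimum over all codes and decoders without feedback. The main tool is an explicit, efficiently list-decodable tree code that approaches the Singleton bound.

## 1. Setting, previous work and results

Logarithms are binary, $x^+=\max(x,0)$, and $H$ is the binary entropy function. Intervals of positions consist of integers.

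The channel is memoryless, with binary input, finite output alphabet $\mathcal Y$, and capacity $0<C<1$. It is symmetric: for an involution $y\mapsto\bar y$, output $y$ has probability $P(y)$ on input 0 and $P(\bar y)$ on input 1. Put $\zeta=\sum_y\sqrt{P(y)P(\bar y)}$ and

$$
\mathcal E(\rho)=\begin{cases}-\log\sum_y\Big(\frac{P(y)^{1/(1+\rho)}+P(\bar y)^{1/(1+\rho)}}2\Big)^{1+\rho},&0\le\rho\le1,\\[4pt]-\rho\log\frac{1+\zeta^{1/\rho}}2,&\rho\ge1,\end{cases}
\qquad E(r)=\sup_{\rho\ge0}\,[\mathcal E(\rho)-\rho r].
$$

Thus $E$ is the larger of the random-coding and expurgated exponents [G]. It is called $E_\zeta$ in [SH].

At rate $R$, source bit $i$ reaches the encoder at channel use $\lceil i/R\rceil$. There is no feedback and no time horizon. A causal encoder and a decoder are **$(R,\beta)$-anytime reliable** if there is a constant $\eta$ such that, for all source sequences and all $T\ge i/R$,

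$$
\Pr[\text{one of the bits }1,\dots,i\text{ is decoded wrongly at time }T]\le\eta\,2^{-\beta(T-i/R)}.\tag{1}
$$

This implies the definition in [SH].

### Best previous results

- Building on Schulman [Sch] and Sahai and Mitter [SM], Sukhavasi and Hassibi [SH, Theorem VI.2] showed that random Toeplitz codes are anytime reliable with high probability for $R<C$ and $\beta<E(R)$. They use maximum-likelihood decoding, which they implement efficiently only for erasures.
- Khina, Halbawi and Hassibi [KHH] applied sequential decoding to these random codes. The expected work per branch is bounded only below the cutoff rate $1-\log(1+\zeta)$, and the work has a Pareto tail.
- Dittmer and Ostrovsky [DO] and Wang [W] recently constructed explicit tree codes of constant rate and distance. Wang's code has rate $1/528$. It is decoded in near-linear time if every suffix has at most a $1/6144$ fraction of symbol errors. His underlying large-alphabet code of length $t$ has rate $1/3$, decoding radius $1/12$, and $O(\log^2t)$ bits per symbol.

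### New results

Define

$$
R_{\rm BZ}(\beta)=\int_0^C\Big(1-\frac{\beta}{E(r)}\Big)^+dr,\qquad E_{\rm BZ}(R)=\sup\{\beta:R<R_{\rm BZ}(\beta)\}.
$$

This is the Blokh–Zyablov exponent, the classical benchmark for polynomial-time *block* codes [BZ, WL]. It is positive for every $R<C$.

**Theorem 1.** For every channel as above, every rational $0<R<C$ and every $0<\beta<E_{\rm BZ}(R)$, there is an $(R,\beta)$-anytime reliable binary linear code with deterministic encoder and decoder. Their work at time $T$, including construction of the code, is polynomial in $T$ for every source sequence and every received sequence.

Call a set $A$ **$\alpha$-dense in $[s,t)$** if $|A\cap[i,t)|\ge\alpha(t-i)$ for all $s\le i<t$.

**Theorem 2.** Let $0<R<\alpha<1$ be rational. There is an integer $N_0$ such that the following holds for every positive multiple $N_*$ of $N_0$. Put $N_u=N_*\lceil\log(u+1)\rceil$ for $u\ge1$. There is an infinite $\mathbb F_2$-linear code whose $u$-th symbol consists of $RN_u$ message bits and $(1-R)N_u$ linear functions of earlier symbols, computable in time $\mathrm{poly}(u)$, with these properties.

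**(a)** Two codewords that first differ in symbol $s$ agree in fewer than $\alpha(t-s)$ symbols of $[s,t)$, for every $t>s$.

**(b)** Given a codeword prefix before $s$ and any word on $[s,t)$, a deterministic $\mathrm{poly}(t)$-time algorithm lists all continuations that agree with the word on an $\alpha$-dense set.

The distance $1-\alpha$ approaches the Singleton bound $1-R$. Together, (a) and (b) give unique decoding when every suffix has at most a $(1-\alpha)/2$ fraction of errors. At rate $1/3$ this radius approaches $1/3$, compared with $1/12$ in [W], and symbols have only $O(\log t)$ bits.

To my knowledge, Theorem 1 gives the first anytime codes that reach the capacity of the binary symmetric channel with polynomial-time decoding, even among randomized constructions. Section 6 gives consequences for binary tree codes and for control.

**Limitations.** The exponent is smaller than the maximum-likelihood exponent $E(R)$, so on the erasure channel the gain over [SH] is explicitness alone. The codes are not time-invariant. The running-time polynomials have large degree, depending on the parameters, so the decoder is slower than that of [W].

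**Method.** Shifting polynomial-valued symbols to separate time scales comes from [Y, DO, W], and recovering coefficients in a suitable order comes from [W]. Our shifts let the *decoder* choose how much of the received word to devote to each message block. This freedom removes the constant-factor losses. We then use multilevel concatenation [BZ] with a causal inner code, and a cost function inspired by generalized minimum distance decoding [F].

Notation introduced in Section 2 or 3 is local to that section.

## 2. Block codes

The following lemma is essentially known. The construction is from [AEL], and its list decoding is studied in [JMST, ST]. We prove the form we need.

**Lemma 3.** Let $r,\gamma>0$ be rational with $r+3\gamma<1$. There are integers $b,L$, with $rb$ an integer, such that for every large power of two $n$ one can construct in polynomial time a linear map $\mathbb F_2^{rbn}\to(\mathbb F_2^b)^n$ with these properties:

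- Encodings of distinct messages agree in fewer than $(r+2\gamma)n$ positions.
- At most $L$ encodings agree with a given word in at least $(r+3\gamma)n$ positions, and they can be listed in deterministic polynomial time.

*Proof.* Put $r'=r+\gamma/2$. We use two standard explicit objects. The first is a binary linear code of length $n$ and rate at least $r/r'$, decodable in polynomial time from $\delta n$ errors for a constant $\delta>0$ (a concatenated code suffices). The second is a bipartite multigraph with $n$ vertices per side and constant degree $\Delta\ge2$, whose normalized biadjacency matrix satisfies $\|A-\mathbf 1\mathbf 1^{\mathsf T}/n\|\le\lambda$. The constant $\lambda$ may be taken as small as we wish [HLW].

Choose $b_0\ge4/\gamma$ with $b_0,rb_0,r'b_0$ integers. Put $b=b_0\Delta$, $k=\lceil8/\gamma\rceil$ and $Q=2^k$. Call two words of $(\mathbb F_2^{b_0})^\Delta$ *close* if they agree in at least $(r+\gamma)\Delta$ positions.

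For a random linear map $\mathbb F_2^{r'b}\to(\mathbb F_2^{b_0})^\Delta$, some nonzero message has image close to 0 with probability at most $2^{r'b+\Delta-(r+\gamma)b}\le2^{-\gamma b/4}\le1/4$. Some word is close to the images of $k$ independent messages with probability at most $2^{b-k\gamma b/4}\le1/4$ (the argument of [ZP]). Fix a *local code* for which neither event occurs. Every word is then close to at most $Q$ local codewords.

Encode a message with $r'b$ interleaved copies of the binary code. Each left vertex encodes its $r'b$ bits with the local code and writes the result on its edges. Each right vertex collects its edges into one symbol.

For a set $Y$ of right vertices, all but $\lambda^2n/\gamma^2$ left vertices $v$ satisfy $(A\mathbf 1_Y)_v\ge|Y|/n-\gamma$. If $\lambda^2/\gamma^2\le\delta/2$, this proves the first property.

*A spectral bound*, following [BRS]. Let $0\le M\le A$ entrywise, and suppose $M$ has $m\ge1$ singular values above $\tau$. Let $F,G$ have the corresponding left and right singular vectors as columns, and denote their rows by $F_v,G_u$. Put $\tilde F_v=F_v\otimes F_v/|F_v|$, or 0 if $F_v=0$, and define $\tilde G_u$ likewise. Then $\sum_v|\tilde F_v|^2=m$. Also $|\sum_v\tilde F_v|\le\sqrt n$, because this sum is $F^{\mathsf T}$ times a matrix with rows of norm at most 1. The same holds for $G$. By Cauchy–Schwarz,

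$$
(m\tau)^2\le\Big(\sum A_{vu}|F_v||G_u|\Big)\Big(\sum A_{vu}\langle\tilde F_v,\tilde G_u\rangle\Big)\le m(\lambda m+1).
$$

So $m\le2/\tau^2$ if $\lambda\le\tau^2/2$.

*Decoding.* At each left vertex, list the local codewords close to the received edge labels. For $i\le Q$, obtain $M_i\le A$ by keeping the edges on which the $i$-th local candidate matches the received label.

Suppose a codeword has agreement set $Y$ with $|Y|\ge(r+3\gamma)n$. At all but $\delta n/2$ left vertices $v$, the entry $(M_i\mathbf 1_Y)_v$ is at least $r+2\gamma$ for the correct index $i$, and below $r+\gamma$ for all others.

By the spectral bound, $M_i\mathbf 1_Y$ lies within $\tau\sqrt n$ of a known subspace of dimension at most $2/\tau^2$. Its norm is at most $\sqrt n$. Hence a constant-size net, computed to polynomial precision, contains a vector within $3\tau\sqrt n$ of it. For every $Q$-tuple of net vectors, choose at each $v$ the index with the largest entry. For the right tuple, at most $\delta n/2+36Q\tau^2n/\gamma^2$ choices are wrong. Since $Q$ and $\delta$ do not depend on $\Delta$, we can choose $\tau$ and then $\lambda$ to make this at most $\delta n$. The binary decoders then recover the message. ∎

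## 3. Proof of Theorem 2

### 3.1 Construction

Put $\gamma=(\alpha-R)/7$ and $\kappa=R+3\gamma=\alpha-4\gamma$. Fix a power of two $K\ge50/\gamma^3$ and put $S_j=K2^j$.

Apply Lemma 3 with parameters $(R+\gamma)/(2K)$ and $\gamma/(4K)$. Write $V=\mathbb F_2^{(R+\gamma)b}$ and $\Sigma=\mathbb F_2^b$. For some $j_0\ge\log K$ and all $j\ge j_0$, we obtain linear maps $C_j:V^{2^j}\to\Sigma^{2S_j}$ such that:

**(B1)** Encodings of distinct messages agree in fewer than $(\kappa-\gamma)2^j$ positions.

**(B2)** At most $L$ messages have agreement at least $\kappa2^j$ with a given word, and they can be listed in polynomial time.

Set $C_j=0$ for $j<j_0$. Put $D_0=\lceil4S_{j_0}/\gamma\rceil$.

**Blocks.** We first work with *slots* $0,1,2,\dots$, which are later grouped into symbols. Define

$$\tau_j(i)=S_j(\lfloor i/S_j\rfloor+2).$$

Then $i+S_j<\tau_j(i)\le i+2S_j$, so $\tau_j(i)$ increases with $j$. The *scale* of $i$ at time $v\ge i$ is the least $j\ge0$ with $v<\tau_j(i)$. It satisfies

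$$
v-i<2S_j,\qquad\text{and}\qquad S_j<2(v-i)\ \text{ if }j\ge1.\tag{2}
$$

The *block* of $i$ at time $v$ is the dyadic interval of length $2^j$ containing $i$. For $j\ge1$, whether $i$ has scale $j$ at time $v$ depends only on $\lfloor i/S_{j-1}\rfloor$, and $2^j$ divides $S_{j-1}$. So the blocks at time $v$ partition $[0,v]$.

**Shifts.** For $p\ge1$ define

$$
\phi_p(v)=\sum_{j:\,2^j\mid p}\big\lceil K2^{-j}(\tau_j(p)-v)\big\rceil^+,\qquad a(v,i)=2\sum_{p=1}^i\phi_p(v)\quad(i\le v).
$$

Each $\phi_p$ is nonnegative and nonincreasing. If $p-1$ and $p$ share a block at time $v$, every $j$ with $2^j\mid p$ is below their scale, so $\phi_p(v)=0$. Hence $a(v,\cdot)$ has a constant value $a(v,B)$ on each block $B$.

For each $j\le\log v$, at most $2K$ values $p\le v$ give a nonzero term, and each term is at most $2K^2$. Thus $a(v,i)=O(\log(v+2))$.

**Encoding.** Slot $i$ holds a message polynomial $x_i\in V[X]$. Define

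$$
c_v=\sum_{B\text{ a block at time }v}X^{a(v,B)}\,C_{\log|B|}(x_B)_{\,v\bmod 2K|B|}\ \in\Sigma[X],\tag{3}
$$

where the block codes act coefficientwise.

Symbol $u$ consists of the slots $[(u-1)h,uh)$, for a constant $h>D_0$. In its last $D_0$ slots we set $x_i=0$. Put $\ell_u=\lceil\log(u+1)\rceil$, and choose an integer $a_0$ such that all shifts at times in symbol $u$ are at most $a_0\ell_u$. The other message polynomials of symbol $u$ have degree below $(\mu-a_0)\ell_u$.

The encoded symbol then has $N_u=hb\mu\ell_u$ bits, so $N_*=hb\mu$. Its rate is

$$(R+\gamma)(1-D_0/h)(1-a_0/\mu).$$

This exceeds $R$ if $h$ is large and $\mu$ is any sufficiently large integer. Take $RN_*$ integral and set surplus message bits to zero, so that the rate is exactly $R$.

### 3.2 Schedules

Let $[s,t)$ be a nonempty interval of slots made of whole symbols. A *schedule* consists of points $s=p_0<\dots<p_m\le t$ with $t-p_m\le D_0$, and nonempty half-open intervals $U_1<\dots<U_m$ in $[s,t)$. For each $k$ we require:

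- Slot $p_{k-1}$ has the same block $B_k$ at all times in $U_k$, and $\max B_k=p_k-1$.
- $|B_k|\ge\max\{2^{j_0},\,\gamma(t-p_{k-1})/(4K)\}$.
- The endpoints of $U_k$ are multiples of $|B_k|/K$.

Call $[p_{k-1},p_k)\subseteq B_k$ the $k$-th *piece*. By (2), once $p_{k-1}$ is given, there are $O(1)$ choices for $B_k$ and $U_k$. So schedules with $m=O(\log t)$ can be enumerated in polynomial time.

**Lemma 4.** If $A$ is $\alpha$-dense in $[s,t)$, some schedule with $m=O(\log t)$ satisfies $|A\cap U_k|\ge\kappa|B_k|$ for all $k$.

*Proof.* Keep a message pointer $p$ and a time pointer $q$, both initially $s$. We proceed in phases. Between phases we maintain

$$|A\cap[q,t)|\ge(\alpha-2\gamma)(t-p).\tag{4}$$

Stop if $t-p\le D_0$. Otherwise start a phase with $\bar p=p$ and $D=t-p$. Raise $q$, if necessary, to $\bar p+\lfloor2\gamma D\rfloor$. By density this preserves (4), since $\alpha(1-2\gamma)\ge\alpha-2\gamma$.

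While $p<\bar p+\gamma D$, make the following *attempt*. Let $B$, of size $2^j$, be the block of $p$ at time $q$. Round $q$ up to a multiple of $2^j/K$. From there, grow an interval $U$ in increments of $2^j/K$, until it contains at least $\kappa2^j$ points of $A$ or its right endpoint is $\tau_j(p)$. Move $q$ to that endpoint. If $U$ has enough points, the attempt succeeds: record $(B,U)$ and set $p=\max B+1$.

As long as $q<t$, each attempt starts with $\gamma D/2\le q-p<D$. By (2),

$$\gamma D/4<S_j<2D.$$

This gives the required lower bound on $|B|$. During an attempt, $q$ passes at most $(\kappa+2/K)2^j\le(\alpha-3\gamma)2^j\le2D/K$ points of $A$.

Call an attempt *regular* if it advances $p$ by $2^j$. Let $S$ be the least $S_j$ exceeding $\gamma D/4$. The scale of an attempt is determined by $\lfloor p/S\rfloor$ and $\lfloor q/S\rfloor$, so it changes at most $10/\gamma$ times in the phase. A failed attempt is followed by a change of scale. A successful irregular attempt is either the first one or follows a change of scale.

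There are therefore at most $21/\gamma$ irregular attempts, even if we add a hypothetical final attempt in which $q$ reaches $t$. The number of points passed during the attempts is at most

$$
(\alpha-3\gamma)(p-\bar p)+\frac{21}\gamma\cdot\frac{2D}K\le(\alpha-3\gamma)(p-\bar p)+\gamma^2D.
$$

Since $p-\bar p\le2\gamma D$, this is below $(\alpha-2\gamma)D$. By (4), $q$ never reaches $t$. At the end of the phase $p-\bar p\ge\gamma D$, so the bound is at most $(\alpha-2\gamma)(p-\bar p)$. This restores (4).

Each phase has $O(1)$ attempts and multiplies $t-p$ by at most $1-\gamma$. ∎

### 3.3 Every schedule separates the equations

**Lemma 5.** For every schedule one can compute integers $w_1,\dots,w_m$ with the following property. Put $w(i)=w_k$ on piece $k$. For $v\in U_k$, the function

$$f(i)=a(v,i)+w(i),\qquad s\le i\le\min(v,p_m-1),$$

attains its minimum exactly on piece $k$.

*Proof.* Put $\theta_l=2\phi_{p_l}(\max U_l)-1$, $w_1=0$ and $w_{l+1}=w_l-\theta_l$.

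Let $|B_l|=2^j$ and $q=\max U_l+1$. Then $2^j\mid p_l$, the number $q$ is a multiple of $2^j/K$, and $q\le\tau_j(p_{l-1})\le\tau_j(p_l)$. So the $j$-th term of $\phi_{p_l}$ drops by one between times $q-1$ and $q$. For $v\in U_k$, it follows that

$$f(p_l)-f(p_l-1)=2\phi_{p_l}(v)-\theta_l$$

is negative for $l<k$ and positive for $l\ge k$.

Inside a piece, $f(p)-f(p-1)=2\phi_p(v)\ge0$. Inside piece $l\le k$ this increment is zero, because $p-1$ and $p$ already share a block at time $\min U_l\le v$. ∎

Denote this minimum by $f_v$, and write $x_i[\nu]$ for the coefficient of $X^\nu$. Let *task* $(\nu,k)$ be to determine

$$\xi=(x_i[\nu+w_k])_{i\in[p_{k-1},p_k)},$$

padded with zeros to an element of $V^{B_k}$. Only $O(m\log t)$ tasks concern coefficients within the degree bounds. Order them by increasing $\nu$.

Suppose the messages before $s$ are known. Those in $[p_m,t)$ are zero by construction. For $v\in U_k$, the coefficient $c_v[\nu+f_v]$ involves $x_i$ only through $x_i[\nu+f_v-a(v,i)]$. By Lemma 5, for unknown $x_i$ this index is at most $\nu+w(i)$, with equality exactly on piece $k$. Hence

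$$
c_v[\nu+f_v]=C_{\log|B_k|}(\xi)_{\,v\bmod2K|B_k|}+(\text{terms known from the prefix and earlier tasks}).\tag{5}
$$

These block-code positions are distinct, because $|U_k|\le2K|B_k|$.

### 3.4 Distance and list decoding

An $\alpha$-dense set of symbols gives an $\alpha$-dense set of slots, since $|A\cap[i,t)|-\alpha(t-i)$ is affine in $i$ between symbol boundaries.

**Distance.** Suppose two messages agree before symbol $s$ and their encodings agree on an $\alpha$-dense set in $[s,t)$. Apply Lemma 4. By (5), (B1) and induction over the tasks, the messages agree on $[s,t)$.

Now let two messages first differ in symbol $s$, and let $A$ be the agreement set of their encodings. If some $t>s$ had $|A\cap[s,t)|\ge\alpha(t-s)$, then $A$ would be $\alpha$-dense in $[s,t)$ for the least such $t$. This is impossible, which proves (a).

**List decoding.** Try every schedule with $m=O(\log t)$. Perform its tasks in a search tree, keeping sets $A_k$ that are initially $U_k$. At task $(\nu,k)$, subtract the known terms in (5) from the received coefficients. Use (B2) to branch over all $\xi$ that match in at least $\kappa|B_k|$ positions of $A_k$. In each child, replace $A_k$ by the set of its positions that match.

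Consider a continuation with $\alpha$-dense agreement set $A$, and the schedule given by Lemma 4. Along its branch $A_k\supseteq A\cap U_k$, so it reaches a leaf.

We bound the tree as in [GGR]. If a node has two or more children, (B1) shows that their matching sets pairwise intersect in fewer than $(\kappa-\gamma)|B_k|$ positions. So every child loses at least $\gamma|B_k|$ elements of $A_k$. A root-to-leaf path therefore contains at most $2Km/\gamma$ branching nodes. There are at most $L^{2Km/\gamma}=\mathrm{poly}(t)$ leaves, and checking each proves (b).

**Systematic form.** The distance argument with $t=s+1$ shows that a symbol depends injectively on its own message bits. An invertible linear map therefore puts it in the form

$$(\text{message}+\text{linear function of the past},\ \text{linear function of the past}).$$

Take the first component as the new message. Agreement sets are unchanged, so Theorem 2 follows. ∎

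## 4. The inner code

### 4.1 Parameters

We have $R<R_{\rm BZ}(\beta)$. Approximating the integral by a Riemann sum, choose $\beta'>\beta$, integers $n$ and $J<nC$, and rationals $E_1\ge\dots\ge E_J$ and $0<R_j<\alpha_j<1$ such that, with $r_j=j/n$,

$$
E_j<E(r_j),\qquad(1-\alpha_j)E_j\ge\beta',\qquad\sum_{j=1}^JR_j=nR.\tag{6}
$$

Let $\rho_j$ maximize $\mathcal E(\rho)-\rho r_j$. Maximizers exist because $\mathcal E$ is bounded and continuous. Comparing the optimality inequalities for two rates gives $\rho_1\ge\dots\ge\rho_J$. Put $\rho'_j=\min(\rho_j,1)$ and $\rho_j''=(\rho_j-1)^+$. Both sequences are nonincreasing.

Write $y\oplus0=y$ and $y\oplus1=\bar y$. The channel output on input $b$ is $\omega\oplus b$, where the noise variables $\omega$ are independent with law $P$.

The next lemma is a pointwise form of Gallager's bounds.

**Lemma 6.** For each $j$ there are a function $\psi_j:\mathcal Y\to\mathbb Q$ with $\psi_j(\bar y)=-\psi_j(y)$, a distribution $Q_j$ with the same support as $P$, and a positive function $g_j(b,y)$ with the following properties. The function $h_j(b)=\sum_yQ_j(y)g_j(b,y)$ satisfies $h_j(0)+h_j(1)=2$. For $b\in\{0,1\}$ and $P(y)>0$,

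$$
E_j+b\psi_j(y)\le\log\frac{Q_j(y)}{P(y)}+\rho_j'\big(\log g_j(b,y)-r_j\big)+\rho''_j\big(\log h_j(b)-r_j\big).\tag{7}
$$

*Proof.* Drop the index $j$. For small $\xi>0$, put $\Lambda(y)=(P(\bar y)+\xi)/(P(y)+\xi)$.

If $\rho\le1$, put $m=(1+\Lambda^{1/(1+\rho)})/2$ and

$$
\tilde{\mathcal E}=-\log\mathbb E_Pm^\rho,\qquad Q=2^{\tilde{\mathcal E}}m^\rho P,\qquad g=\frac{\Lambda^{b/(1+\rho)}}m,\qquad\psi=\frac{\rho\log\Lambda}{1+\rho}.
$$

If $\rho>1$, put $\tilde\zeta=\mathbb E_P\sqrt\Lambda$ and

$$
\tilde{\mathcal E}=-\rho\log\frac{1+\tilde\zeta^{1/\rho}}2,\qquad Q=P,\qquad g=\frac{2\tilde\zeta^{b/\rho}}{1+\tilde\zeta^{1/\rho}}\Big(\frac{\sqrt\Lambda}{\tilde\zeta}\Big)^b,\qquad\psi=\frac{\log\Lambda}2.
$$

In both cases $h(0)+h(1)=2$, and the right side of (7) equals $\tilde{\mathcal E}-\rho r+b\psi(y)$. As $\xi\to0$ we have $\tilde{\mathcal E}\to\mathcal E(\rho)$; in the first case, average the terms for $y$ and $\bar y$. So (7) holds strictly for small $\xi$, and we may perturb $\psi$ to an odd rational function. ∎

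### 4.2 Construction

A *step* consists of $n$ channel uses. The inner input at step $\tau$ is $z_\tau\in\mathbb F_2^J$, and its coordinates are called *levels*. Level $j$ will carry, one bit per step, the code of Theorem 2 with parameters $(R_j,\alpha_j)$. All levels use the same $N_*$, so symbol $u$ occupies the same $N_u$ steps at every level. Let $N(\tau)=O(\log(\tau+1))$ be the length of the symbol containing step $\tau$.

Let $\epsilon\le1/3$ be the reciprocal of a large integer, fixed at the end. **From now on, constants in $O(\cdot)$ do not depend on $\epsilon$.** Constants denoted $c$, and running-time polynomials, may depend on it.

Put $M_\sigma=M_0+N(\sigma)/\epsilon$, where $M_0$ is chosen below. Step $\tau$ *remembers* step $\sigma$ if $\sigma\le\tau<\sigma+M_\sigma$. The inner encoder has the form

$$(Gz)_\tau=\sum_{\sigma\text{ remembered by }\tau}G_{\tau\sigma}z_\sigma\ \in\mathbb F_2^n.$$

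Let $e$ be an input array on an interval $I$, regarded as zero before $I$. Call $\tau\in I$ *active* if it remembers some $\sigma$ with $e_\sigma\ne0$. The *type* of $e$ is the function $\theta_e$ defined as follows. At inactive steps it is 0. At an active step $\tau$ it is the highest level at which $e$ has been nonzero up to and including $\tau$.

Every run of active steps, except possibly the last, has length at least $M_0$, and $\theta_e$ is nondecreasing along active steps. So the number $\nu(e)$ of changes of $\theta_e$, starting from the value 0, is at most $2|I|/M_0+J+2$. Also $M_\sigma\ge3N(\sigma)$ and $N_{u+1}\le2N_u$, so

$$\text{if }e\text{ is nonzero in symbol }u,\text{ all steps of }I\text{ in symbol }u+1\text{ are active.}\tag{8}$$

Set $E_0=0$, $\psi_0=0$, $g_0=h_0=1$ and $Q_0=P$. For a set $F\subseteq I$ define the *score*

$$
S_F(e,\omega)=\sum_{\tau\in F}\sum_{i=1}^n\Big[E_{\theta_e(\tau)}+(Ge)_{\tau,i}\,\psi_{\theta_e(\tau)}(\omega_{\tau,i})\Big].
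$$

Since each $\psi_j$ is odd,

$$
S_F(e,\omega)+S_F(e,\omega\oplus Ge)=2n\sum_{\tau\in F}E_{\theta_e(\tau)}.\tag{9}
$$

**Lemma 7.** For a suitable $M_0$, the matrices $G_{\tau\sigma}$ can be computed deterministically in time $\mathrm{poly}(\tau)$ so that every interval $I$ of length $d$ satisfies

$$\mathbb E_\omega\max_{e\text{ on }I}2^{S_I(e,\omega)}\le c\,2^{O(\epsilon d)}.$$

*Proof.* **Choosing $G$.** Define

$$
\Pi(e)=\prod_{\tau\in I}\Big(2^{-\theta_e(\tau)}\prod_{i=1}^nh_{\theta_e(\tau)}\big((Ge)_{\tau,i}\big)\Big).
$$

Choose a rational $0<\delta<1$ and rational functions $\tilde h_j\ge h_j$, with $\tilde h_0=1$, such that

$$
\chi:=(1-\epsilon)(1+2^J\delta)\max_j\Big(\frac{\tilde h_j(0)+\tilde h_j(1)}2\Big)^n<1.
$$

Choose an integer $M_0$ with $\delta^{2/M_0}\ge1-\epsilon$. Define $\tilde\Pi$ using $\tilde h$ in place of $h$, and consider the potential

$$
\Phi_\tau=\sum_{s=1}^{\tau}(1-\epsilon)^{\tau-s+1}\sum_{e\text{ on }[s,\tau]}\delta^{\nu(e)}\tilde\Pi(e).
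$$

Fix all earlier matrices and choose those of step $\tau$ uniformly. If $\tau$ is active, $(Ge)_\tau$ is uniform. Consider extending a possibly empty array whose current type value is $j$. At most $2^j$ extensions keep this value, and each receives the factor $2^{-j}$. There are at most $2^J$ other extensions, and each receives a factor $\delta$. Hence

$$\mathbb E\Phi_\tau\le\chi(\Phi_{\tau-1}+1).$$

Choosing the matrices that minimize $\Phi_\tau$ keeps $\Phi_\tau\le\chi/(1-\chi)$ forever.

There are at most $2^{nJM_\tau}=\mathrm{poly}(\tau)$ choices. The potential is evaluated exactly by dynamic programming. A state records the remembered inputs, the highest level seen and the current type value. There are $\mathrm{poly}(\tau)$ states, and all rationals have polynomial bit length.

The bounds on $\Phi_\tau$ and $\nu(e)$ give

$$\sum_{e\text{ on }I}\Pi(e)\le c\,2^{O(\epsilon d)}.\tag{10}$$

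The number of types on $I$ is also at most $c\,2^{O(\epsilon d)}$. Indeed, the sum of $\delta^{\text{number of changes}}$ over all functions $I\to\{0,\dots,J\}$ is $(1+J\delta)^d\le(1-\epsilon)^{-d}$.

**Bounding the score.** Fix a type $\theta$ on $I$. Let $Q^\theta$ be the product law using $Q_{\theta(\tau)}$ at step $\tau$, and let $P^I$ be the true noise law. Define $\Pi(e,\omega)$ like $\Pi(e)$, with $g_j(\cdot,\omega_{\tau,i})$ in place of $h_j$. Put

$$
Z_\theta(\omega)=1+\sum_{I'\text{ a nonempty prefix of }I}\ \sum_{e\text{ on }I'\text{ of type }\theta|_{I'}}\Pi(e,\omega).
$$

By (10), $\mathbb E_{Q^\theta}Z_\theta\le1+dc\,2^{O(\epsilon d)}$.

For $e$ of type $\theta$, sum (7) over the active steps. At the end of each step, the partial sum of the terms $\log g_j-r_j$ is at most $\log Z_\theta$, and $\log Z_\theta\ge0$. Their weights $\rho'_j$ lie in $[0,1]$ and are nonincreasing along active steps. By Abel summation, their weighted sum is at most $\log Z_\theta$.

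The same argument and (10) bound the weighted sum of the terms $\log h_j-r_j$ by $c+O(\epsilon d)$. Therefore

$$
2^{S_I(e,\omega)}\le c\,2^{O(\epsilon d)}\,\frac{Q^\theta(\omega)}{P^I(\omega)}\,Z_\theta(\omega).
$$

Take expectations and sum over types. The factor $d$ is absorbed into $c\,2^{\epsilon d}$. ∎

## 5. Proof of Theorem 1

### 5.1 The encoder and a reduction

At level $j$, place message bits at the steps $\tau$ where $\lfloor R_j\tau\rfloor>\lfloor R_j(\tau-1)\rfloor$, and parity bits at the other steps. Each symbol gets exactly $R_jN_u$ message positions. Parity bits depend only on earlier symbols, so they are available when needed. Call the resulting array $z$, with levels $z^j$. After one idle step, transmit $Gz$. The receiver sees $y=\omega\oplus Gz$.

The first $\tau$ steps use between $nR\tau-J$ and $nR\tau$ source bits. So the encoder is causal, and each source bit enters $z$ within $O(1)$ channel uses of its arrival.

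**Proposition 8.** There is a deterministic $\mathrm{poly}(t)$-time rule that, given $z_1,\dots,z_{s-1}$ and the outputs through step $t\ge s$, finds $z_s$ except with probability

$$c\,2^{-n\beta'd+O(\epsilon d)},\qquad d=t-s+1.$$

The decoder at step $t$ applies this rule for $s=1,\dots,t$, using its own earlier decisions and recomputing parity bits from them. At its first error, the rule has failed on a correct prefix. Choose $\epsilon$ so that the exponent above is at least $n\beta d$. Summing a geometric series over the location of the first error gives (1). It remains to prove the proposition.

Put $I=[s,t]$ and $N=N(t)$. We may assume $t$, and hence $N$, exceeds any given constant, since finitely many pairs $(s,t)$ are absorbed into $c$. In particular, $M_t\le2N/\epsilon$.

The symbols meeting $I$ have length at most $N$ and average length at least $N-3N_*\ge(1-\epsilon)N$. This holds because the average of $\log(u'/u)$ over an interval of positive integers $u$ ending at $u'$ is below 2. So when $d\ge N/(2\epsilon)$, the total length of any set of these symbols equals $N$ times their number, up to $O(\epsilon d)$. We use this to convert fractions of symbols into fractions of steps.

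### 5.2 Short windows: $d\le N/\epsilon^3$

Enumerate the valid continuations $z'$ of the known prefix through step $t$. Choose one minimizing

$$\kappa(z')=\max_{e\text{ on }I}S_I(e,y\oplus Gz').$$

This takes polynomial time, since $2^{Jd}=\mathrm{poly}(t)$.

Suppose $z'_s\ne z_s$, and put $e=z+z'$. We claim that

$$\sum_{\tau\in I}E_{\theta_e(\tau)}\ge\beta'd-O(\epsilon d).\tag{11}$$

For large $t$ we have $N(s)\ge N/2$. If $d\le N/(2\epsilon)$, every step of $I$ is therefore active, and (11) follows from $E_j\ge\beta'$.

Otherwise, split $I$ into at most $J$ intervals on which the highest level that has differed so far is constant. An interval $I'$ with value $j$ begins at the first difference at level $j$. By Theorem 2(a) and (8), it has at least $(1-\alpha_j)|I'|-O(\epsilon d)$ active steps, all of type value $j$. Now (6) gives (11).

By (9) and (11), $\kappa(z)+\kappa(z')\ge2n\beta'd-O(\epsilon d)$. Since $\kappa(z')\le\kappa(z)$, an error implies

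$$\max_eS_I(e,\omega)=\kappa(z)\ge n\beta'd-O(\epsilon d).$$

Lemma 7 and Markov's inequality finish this case.

### 5.3 Long windows: $d>N/\epsilon^3$

Here we cannot enumerate continuations, and the end of the window may be too noisy to list-decode. We minimize a cost over a larger set of arrays, which contains the transmitted one and can be searched efficiently.

**Frames and costs.** Let $u_0$ be the symbol containing $s$. Starting there, group the symbols into *frames* of $\epsilon^{-2}$ symbols, and keep the frames completed by step $t$. They cover a range $[u_0,u_*)$ of symbols, of total length $d\pm O(\epsilon d)$. Each frame has at most $\epsilon d$ steps, and there are $O(\epsilon^2d/N)$ frames.

For a frame $F$, let $F^\circ$ consist of its steps that remember nothing before $F$. Then $|F\setminus F^\circ|\le2N/\epsilon$. For an arbitrary array $z'$, put

$$
\kappa_F(z')=\max_{e\text{ on }F}S_{F^\circ}(e,y\oplus Gz'),\qquad\kappa(z')=\sum_F\kappa_F(z').
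$$

The cost $\kappa_F$ is nonnegative, as $e=0$ shows. It depends only on $z'|_F$, and all its values can be tabulated in polynomial time.

The noise in different frames is independent and the scores per step are bounded. So Lemma 7 gives, for large $t$,

$$
\mathbb E\,2^{\kappa(z)}\le\prod_Fc\,2^{O(\epsilon|F|+N/\epsilon)}\le2^{O(\epsilon d)}.\tag{12}
$$

Suppose $z'$ and $z''$ agree on $F$ at all levels above $j$, and the symbols of $F$ in which their $j$-th levels differ have total length $\Delta$. Apply (8) and (9) to their difference on $F$. Every active step has type value at most $j$, so

$$\kappa_F(z')+\kappa_F(z'')\ge2nE_j\Delta-O(N/\epsilon).\tag{13}$$

**Admissible arrays.** For an array $z'$ and a level $j$, define a *reference word* frame by frame. On $F$, take the lexicographically first minimizer of $\kappa_F$ among arrays that agree with $z'$ above level $j$, and keep its level $j$. Let $A_j$ be the set of symbols where $z'^j$ agrees with this reference word.

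Call $z'$ *admissible* if there are indices $u_0\le b_1\le\dots\le b_J\le b_{J+1}=u_*$ such that, for every $j$:

1. On $[u_0,b_j)$, the word $z'^j$ continues the known level-$j$ codeword prefix before $u_0$, and $A_j$ is $\alpha_j$-dense in $[u_0,b_j)$.
2. $|A_j\cap[b_j,b)|\le\alpha_j(b-b_j)$ for all $b_j\le b\le b_{j+1}$.

The rule finds an admissible array $z'$ of minimum cost and returns $z'_s$.

**The transmitted array is admissible.** For $j=J,\dots,1$, choose $b_j$ to maximize

$$|A_j\cap[u_0,b)|-\alpha_j(b-u_0)\qquad\text{over }u_0\le b\le b_{j+1}.$$

Maximality gives both the density in condition 1 and condition 2.

**The minimum can be found in polynomial time.** Enumerate $b_1,\dots,b_J$ and the entire contents of the at most $J$ frames containing these symbols. There are polynomially many choices.

Proceed from level $J$ down to level 1. When level $j$ is reached, all higher levels are fixed on every frame meeting $[u_0,b_{j+1})$. So its reference word is known there. Theorem 2(b) lists the possibilities for $z'^j$ on $[u_0,b_j)$. Branch over those consistent with the enumerated frames. Since $J$ is constant, there are polynomially many branches.

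In each branch, the only constraints on the remaining bits are those of condition 2, which count agreements with known words. The cost is additive over frames, and each frame has polynomially many possible contents. Dynamic programming over frames, with $J$ agreement counters, finds the minimum.

**Wrong admissible arrays are separated from $z$.** Let $z'$ be admissible and differ from $z$ in symbol $u_0$. Let $f_j$ be the smaller of $b_j$ and the first symbol where $z'^j\ne z^j$, taking $f_j=b_j$ if there is none. Put

$$v_{J+1}=u_*,\qquad v_j=\min(f_j,v_{j+1}).$$

Then $v_1=u_0$, so the intervals $[v_j,v_{j+1})$ partition $[u_0,u_*)$.

Consider a nonempty one. It starts at $f_j$ and ends no later than $b_{j+1}$. On it, $z$ and $z'$ agree above level $j$. Split it into the part before $b_j$ and the part from $b_j$ onward. Either part may be empty.

- On the first part, $z^j$ and $z'^j$ are codewords that first differ at its initial symbol. By Theorem 2(a), they differ in at least a $1-\alpha_j$ fraction of its symbols. On each frame inside this part, apply (13) to $z$ and $z'$.
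- On the second part, condition 2 says that $z'^j$ differs from its reference word in at least a $1-\alpha_j$ fraction of symbols. On each frame $F$ inside this part, let $\hat z$ be the minimizer defining the reference word. Since $z$ has the same higher levels, $\kappa_F(z)\ge\kappa_F(\hat z)$. Apply (13) to $\hat z$ and $z'$.

At most $2J$ frames are not contained in a single part. They have nonnegative cost and total length $O(\epsilon d)$. The error terms in (13) also sum to $O(\epsilon d)$. By (6),

$$\kappa(z)+\kappa(z')\ge2n\beta'd-O(\epsilon d).$$

Since $z$ is admissible, an error implies $\kappa(z)\ge n\beta'd-O(\epsilon d)$. Now (12) and Markov's inequality prove Proposition 8, and hence Theorem 1. ∎

## 6. Consequences

**Comparison with the optimal exponent.** The ratio $E_{\rm BZ}(R)/E(R)$ tends to 1 as $R\to0$, and to $1/4$ as $R\to C$.

For the first limit, $E_{\rm BZ}\le E$, and $R_{\rm BZ}(\beta)>0$ for every $\beta<E(0^+)$. For the second, use the standard expansion $E(C-x)\sim ax^2$ with $a>0$ [G]. Substituting $x=w\sqrt{\beta/a}$ and applying dominated convergence gives, as $\beta\to0$,

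$$
C-R_{\rm BZ}(\beta)=\int_0^C\min\Big(1,\frac\beta{E(C-x)}\Big)dx\sim\sqrt{\frac\beta a}\int_0^\infty\min(1,w^{-2})\,dw=2\sqrt{\frac\beta a}.
$$

Without feedback, the delay exponent cannot exceed the sphere-packing exponent (Pinsker's bound; see [Sa]), which equals $E(R)$ near capacity. So Theorem 1 is within a factor $4+o(1)$ of optimal there.

**Binary tree codes.** Let $0<\delta<1/2$, and let $R>0$ be rational and below the Blokh–Zyablov rate

$$\int_0^{1-H(\delta)}\Big(1-\frac{\delta}{H^{-1}(1-r)}\Big)dr.$$

Then there is an explicit causal binary linear code of rate $R$ with the following property. Streams that first differ in bit $i$ have encodings differing in at least $\delta(T-i/R)-O(1)$ of the first $T$ positions. The achievable rate tends to 1 as $\delta\to0$.

To see this, take the erasure channel with erasure probability $0<p<\delta$. It has $E(r)=H^{-1}(1-r)\log(1/p)$ for $r\le1-H(\delta)$. Apply Theorem 1 with $\beta=\delta\log(1/p)$. If the two encodings differ in $w$ positions, all of these are erased with probability $p^w$, and the decoder then errs on one of the two streams. Thus $p^w\le2\eta\,2^{-\beta(T-i/R)}$, which is the claim.

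**Control.** In Section 5, the cost $\kappa(z)$ of the transmitted array depends only on the channel noise. So (1) also holds when source bits depend on past noise, as they do in a closed loop. The stabilization theorems of [SH, Sections VIII–IX] ask only for an anytime code with rate and exponent above plant-dependent thresholds $R^*$ and $\beta^*$. Whenever the chosen rate satisfies $R^*<R<R_{\rm BZ}(\beta^*)$, Theorem 1 supplies such a code explicitly, with a worst-case polynomial-time decoder.

Whether polynomial-time anytime codes can attain $E(R)$ itself on every symmetric channel is not settled here.
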